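\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Optimal regularity of 2D density patches\\ for inhomogeneous Navier-Stokes}
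\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns Lions' question of whether the inhomogeneous incompressible Navier-Stokes equations preserve the regularity of a density patch. We work in the plane, and either density may vanish. For every $s>0$ we show that $C^{1+s}$ regularity persists for all time if the initial velocity is in $H^s$, or just in $B^s_{2,\infty}$, and that this exponent cannot be lowered. For velocities in $L^2$ we prove that the boundary keeps finite length, but that the answer to Lions' question is negative: an explicit datum winds any smooth boundary into an infinite spiral at all positive times.
\end{abstract}

\section{Introduction}

We study the inhomogeneous incompressible Navier-Stokes system in $\R^2$,
\begin{equation}\label{INS}
\begin{gathered}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \dv u=0,\\
\rho(\partial_tu+u\cdot\nabla u)=\Delta u-\nabla P,
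\end{gathered}
\end{equation}
for the density $\rho$, velocity $u$ and pressure $P$, starting from a patch
\begin{equation}\label{patch}
\rho_0=\rho_11_{D_0}+\rho_21_{D_0^c},\qquad \rho_1,\rho_2\ge0,\qquad \bar\rho:=\tfrac12(\rho_1+\rho_2)>0.
\end{equation}
Lions \cite{Lions} constructed global weak solutions of finite energy, for which the density remains a patch $D(t)$. He asked whether $D(t)$ keeps the regularity of $D_0$, for a drop surrounded by vacuum ($\rho_2=0$) or a bubble of vacuum ($\rho_1=0$).

The first answers were given for positive densities. Liao and Zhang \cite{LZ1,LZ2,LZ3} propagated $W^{k+2,p}$ regularity, $k\ge1$, $2<p<4$, for velocities with striated regularity. Danchin and Zhang \cite{DZ} treated $C^{1+\gamma}$ patches, $0<\gamma<1$, under smallness assumptions. Gancedo and Garc\'ia-Ju\'arez \cite{GG} proved without any smallness that $C^{1+\gamma}$, $W^{2,\infty}$ and $C^{2+\gamma}$ boundaries persist if $u_0\in H^\sigma$ with $\sigma>\gamma$, $\sigma>1$ and $\sigma>1+\gamma$, respectively.

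With vacuum, $C^{1+\gamma}$ regularity was propagated for $H^1$ velocities by Danchin and Mucha \cite{DM} in the torus and in bounded domains, and in the plane by Prange and Tan \cite{PT} and by Hao, Shao, Wei and Zhang \cite{HSWZ1}. The assumption was lowered to $H^\sigma$, $\sigma>\gamma$, in \cite{GGL}, and to $\dot B^0_{2,1}\cap\dot B^\gamma_{2,1}$ by \v{S}kondri\'c and Violini \cite{SV}, who also showed that Lipschitz drops stay Lipschitz if $u_0\in\dot B^0_{2,1}$. For $u_0\in L^2$, solutions that regularize instantly were constructed in \cite{HSWZ2,SV}. Violini \cite{V} proved that the boundary of the drop then keeps Hausdorff dimension one, and left open its geometry, in particular whether its length can become infinite.

In this paper we find the exact threshold in the Sobolev scale, at every order of regularity and for all densities \eqref{patch}.

First, we show that for every $s>0$ a $C^{1+s}$ boundary stays $C^{1+s}$ if $u_0\in B^s_{2,\infty}$ (Theorem \ref{main}). Since $B^s_{2,1}\subset H^s\subset B^s_{2,\infty}$, this improves the $C^{1+\gamma}$ and $C^{2+\gamma}$ persistence results of \cite{GG,SV}. With vacuum it appears to be the first result beyond $C^{1+\gamma}$, and it implies that $C^\infty$ drops and bubbles with smooth data remain $C^\infty$. At integer $s$ it is a statement about Zygmund classes, so it does not contain the $W^{2,\infty}$ theorem of \cite{GG}. We also prove that for any $u_0\in L^2$ the class $C^{1+s}$ can be neither lost nor gained at a positive time (Theorem \ref{positive}).

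The proof uses relabelings of the particles that slide along the interface. They leave the Lagrangian equations invariant, so tangential regularity becomes regular dependence on a parameter. This use of a symmetry goes back to Ebin and Marsden \cite{EM} and Angenent \cite{An}. It reduces all orders to one low regularity estimate, which has to be free of losses and valid with vacuum.

Second, we show that the exponent is optimal: $H^\sigma$ velocities always preserve $C^{1+s}$ if and only if $\sigma\ge s$ (Theorem \ref{sharp}).

Finally, we consider $u_0\in L^2$. The length of the boundary remains finite (Theorem \ref{length}), which answers the question in \cite{V}. However, the boundary can instantly become an infinite spiral (Theorem \ref{spiral}), even if $u_0\in\dot B^0_{2,b}$ for all $b>1$. Thus Lions' question has a negative answer in the energy class, and the index $1$ in \cite{SV} is optimal. A loss of Lipschitz regularity was anticipated in \cite{SV,V} by comparison with the heat equation, but we know of no previous example with $\rho_1\ne\rho_2$. Both counterexamples come from integrating the momentum equation along trajectories, an idea familiar from compressible flows \cite{De}.

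Section 2 fixes the notation and Section 3 describes the solutions and their trajectories. Section 4 proves persistence of regularity and Section 5 its optimality. Sections 6 and 7 deal with $L^2$ velocities and depend only on Section 3.

\section{Notation}

We write $D_t=\partial_t+u\cdot\nabla$, $(\nabla u)_{ij}=\partial_ju^i$, $x^\perp=Jx=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $B_R=B(0,R)$. We fix a smooth radial cutoff $\chi$, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$.

For Besov spaces see \cite{BCD}. For $\alpha>0$ we set $C^\alpha=B^\alpha_{\infty,\infty}$, which is the H\"older space if $\alpha$ is not an integer and the Zygmund space otherwise. These are algebras, stable under composition and inversion if $\alpha>1$. Composition with a bi-Lipschitz map whose gradient is in $C^s$ preserves $B^s_{2,\infty}$. For $0<\eps<1$ we put $[p]_\eps=\sup_{0<|x-y|\le1}|p(x)-p(y)|/|x-y|^\eps$.

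Let $\theta\mapsto U_\theta$ be a curve in a normed space, defined on an interval, and let $\delta_hU_\theta=U_{\theta+h}-U_\theta$. We say that it is of class $\cC^r$ if
\[
\|\delta_h^mU_\theta\|\le C_mh^{\min(m,r)}\qquad\text{for all integers }m\ge0,
\]
whenever $0<h\le1$ and the left side is defined. For a bounded curve and non-integer $r$ it is enough to check one $m>r$ (Marchaud's inequality). We shall use the Leibniz rule
\begin{equation}\label{leib}
\delta_h^m(f_\theta g_\theta)=\sum_{j=0}^m\binom mj\delta_h^jf_\theta\;\delta_h^{m-j}g_{\theta+jh}.
\end{equation}

\section{Weak solutions and particle trajectories}

Throughout the paper $\rho_0$ is given by \eqref{patch}, $D_0$ is a bounded simply connected Lipschitz domain, and $u_0\in L^2$ is divergence-free.

\begin{defi}
A solution is a global weak solution of \eqref{INS} with $0\le\rho\le\|\rho_0\|_{L^\infty}$, such that $\sqrt\rho u\in C([0,\infty);L^2)$ has initial value $\sqrt{\rho_0}u_0$, and
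\begin{equation}\label{class}
\begin{gathered}
\sqrt\rho u,\ t^{1/2}\nabla u,\ t\sqrt\rho D_tu\in L^\infty(\R^+;L^2),\\
\nabla u,\ t^{1/2}\sqrt\rho D_tu,\ t\nabla D_tu\in L^2(\R^+;L^2),\qquad t^{1/2}\nabla u\in L^2(\R^+;L^\infty).
\end{gathered}
\end{equation}
\end{defi}

By \cite[Theorem 1.1]{HSWZ2}, such a solution exists for every bounded $\rho_0\ge0$, $\rho_0\not\equiv0$, and every divergence-free $u_0\in L^2$. For patches it is unique and coincides with Lions' solution if $\rho_1,\rho_2>0$ \cite{HSWZ2} or if $u_0\in H^1$ \cite{HSWZ1}. For drops with $u_0\in L^2$, uniqueness in a slightly smaller class is proved in \cite{V}. Our results hold for every solution and do not use uniqueness.

For $t,t_0>0$, let $X_{t,t_0}$ be the flow of $u$ from time $t_0$ to time $t$. For drops, versions of (i)--(iii) below appear in \cite{SV,V}.

\begin{prop}\label{flow}
Every solution has the following properties.

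{\rm(i)} As $t_0\to0$, $X_{t,t_0}$ converges locally uniformly to an area-preserving homeomorphism $X_t=X_{t,0}$, and $\rho(t)\circ X_t=\rho_0$. We set $D(t)=X_t(D_0)$.

{\rm(ii)} There is $K_0$ such that, uniformly in $a\in\supp\rho_0$,
\begin{gather}
\sup_{B(a,2\ell)}|u(t)|\les\ell^{-1}+\ell^{1/4}\|\nabla u(t)\|_{L^{8/3}}\qquad\text{if }K_0\sqrt t\le\ell\le1,\label{local}\\
\sup_{0\le t_0\le t}|X_{t,t_0}(a)-a|=o(\sqrt t)\qquad\text{as }t\to0.\label{displ}
\end{gather}

{\rm(iii)} $t^{3/4}\nabla^2u\in L^2(0,T;L^4)$ for all $T$. In particular $\nabla X_{t,t_0}\in C^{1/2}$, locally uniformly in $t,t_0>0$.

{\rm(iv)} For $0<\la\le1$ and smooth divergence-free $\bar u\in H^1\cap W^{1,\infty}$,
\begin{multline}\label{relative}
\sup_{t\le\la^2}\|\sqrt{\rho_0}\,(u(t)\circ X_t-u_0)\|_{L^2}+\|\nabla u\|_{L^2(0,\la^2;L^2)}\\
\les\|u_0-\bar u\|_{L^2}+\la\|\nabla\bar u\|_{L^2}+\la^2\|\nabla\bar u\|_{L^\infty}.
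\end{multline}
\end{prop}

\begin{proof}
As in \cite[Lemma 2.1]{HSWZ1}, testing the density equation with $\varphi^2$ gives
\[
\big|\|\varphi\sqrt{\rho(t)}\|_{L^2}-\|\varphi\sqrt{\rho_0}\|_{L^2}\big|\les t\|\nabla\varphi\|_{L^\infty}.
\]
Since $D_0$ is Lipschitz, for $K_0$ large we deduce
\begin{equation}\label{mass}
\int_{B(a,\ell)}\rho(t)\gtrsim\ell^2,\qquad a\in\supp\rho_0,\quad K_0\sqrt t\le\ell\le1.
\end{equation}
Hence $|u(t)|\les\ell^{-1}$ at some point of this ball, and Morrey's inequality gives \eqref{local}. The same argument in one large ball gives $|u(t,x)|\les(1+|x|)^{1/4}(1+\|\nabla u\|_{L^{8/3}})$ for $t\le T$. By \eqref{class},
\begin{equation}\label{g}
g(t):=t^{1/8}\|\nabla u\|_{L^{8/3}}\le\|\nabla u\|_{L^2}^{3/4}\big(t^{1/2}\|\nabla u\|_{L^\infty}\big)^{1/4}\in L^2(\R^+).
\end{equation}
So trajectories exist on $[0,T]$ through every point, and locally they move by $O(t_0^{3/8})$ during $[0,t_0]$. On the other hand, the Lipschitz constant of $X_{t,t_0}$ is at most $\exp(C\sqrt{\log(t/t_0)})$. Therefore trajectories from $t=0$ are unique and $X_{t,t_0}\to X_t$. The map $X_t$ is a continuous bijection, hence a homeomorphism. As $X_{t,t_0}$ pushes $dx$ to $dx$ and $\rho(t_0)dx$ to $\rho(t)dx$, (i) follows in the limit.

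By \eqref{local} with $\ell=K\sqrt t$, $K\ge K_0$, the displacement in \eqref{displ} is at most $C\sqrt t\,(K^{-1}+K^{1/4}\|g\|_{L^2(0,t)})$ as long as the particle stays in $B(a,2\ell)$. Taking $K$ large and then $t$ small proves \eqref{displ}.

For small $t$, \eqref{displ} allows us to cover $\supp\rho(t)$, with bounded overlap, by balls of radius comparable to $\sqrt t$ satisfying \eqref{mass}. The Poincar\'e-Sobolev inequality on each ball yields
\[
\|\rho f\|_{L^4}\les t^{-1/4}\|\sqrt\rho f\|_{L^2}+t^{1/4}\|\nabla f\|_{L^2}.
\]
The flow between positive times is bi-Lipschitz, so this extends to $t\le T$. We get (iii) by taking $f=D_tu$ and using the Stokes estimate
\begin{equation}\label{stokes}
\|\nabla^2u\|_{L^q}+\|\nabla P\|_{L^q}\les\|\rho D_tu\|_{L^q},\qquad 2\le q\le4.
\end{equation}

For a.e.\ $t$ we have
\begin{equation}\label{weak}
\int\rho D_tu\cdot\phi+\int\nabla u:\nabla\phi=0\qquad\text{if }\dv\phi=0\text{ and }\sqrt\rho\phi,\nabla\phi\in L^2,
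\end{equation}
because compactly supported fields are dense among such $\phi$. (If $\rho_2=0$, constants are approximated by a logarithmic cutoff of the stream function.) Thus
\[
\frac12\frac d{dt}\|\sqrt\rho(u-\bar u)\|_{L^2}^2+\int\nabla u:\nabla(u-\bar u)=-\int\rho(u\cdot\nabla\bar u)\cdot(u-\bar u).
\]
The right side is $\les\|\nabla\bar u\|_{L^\infty}\|\sqrt\rho(u-\bar u)\|_{L^2}$. Integrating, and using $\|\sqrt{\rho_0}(\bar u\circ X_t-\bar u)\|_{L^2}\les t\|\nabla\bar u\|_{L^\infty}$, we obtain (iv).
\end{proof}

\section{Persistence of $C^{1+s}$ regularity}

This section contains the main result, together with its counterpart for positive times.

\begin{thm}\label{main}
Assume $s>0$, $\rho_1,\rho_2\ge0$ and $\rho_1+\rho_2>0$. Let $\partial D_0\in C^{1+s}$ and let $u_0\in B^s_{2,\infty}$ be divergence-free. Then
\[
\rho(t)=\rho_11_{D(t)}+\rho_21_{D(t)^c}\quad\text{and}\quad\partial D(t)\in C^{1+s}\qquad\text{for all }t\ge0.
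\]
Moreover, $X_t$ is a $C^1$ diffeomorphism, and $X_t\circ z_0\in L^\infty(0,T;C^{1+s})$ for every $T>0$ and every regular $C^{1+s}$ parametrization $z_0$ of $\partial D_0$.
\end{thm}

\begin{thm}\label{positive}
Let $s>0$, let $D_0$ be Lipschitz and let $u_0\in L^2$. If $\partial D(t)\in C^{1+s}$ for one $t>0$, then the same holds for all $t>0$.
\end{thm}

\noindent\emph{Proof of Theorems \ref{main} and \ref{positive}.} Fix
\[
\sigma=\min(s/2,1),\qquad0<\eps<\sigma/6,\qquad r=s-\eps\notin\mathbb N,\qquad q=2/(1-\eps).
\]
We work on an interval $[t_0,t_0+\Lambda^2]$, with $\Lambda\le1$ a power of $2$, and label the particles by their position at a time $t_1$ of this interval. There are two cases:
\begin{itemize}
\item[(a)] $t_0=t_1=0$, under the hypotheses of Theorem \ref{main};
\item[(b)] $t_0$ ranges in a compact subset of $(0,\infty)$, under those of Theorem \ref{positive}.
\end{itemize}
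In case (b), Proposition \ref{flow}(iii) shows that the domains $D(t_1)$ have uniformly bounded diameter and Lipschitz character. The constants in the four lemmas below depend on $D(t_1)$ only through these, and do not depend on $\Lambda$. Until Section \ref{sec:pos} we translate time so that $t_0=0$, which preserves \eqref{class} and Proposition \ref{flow}(iii).

\subsection{The Lagrangian equations}

Let $\varrho=\rho(t_1)$ and let $\Omega$ be the interior of its support. We set
\[
H=L^2(\varrho\,dx),\qquad V=\{w\in H^1_{loc}(\R^2):\ \|w\|_V:=\|w\|_H+\|\nabla w\|_{L^2}<\infty\},
\]
and denote by $V_0$ the divergence-free fields in $V$. For $f\in H$, we regard $\varrho f$ as an element of $V'$. As $\Omega$ is Lipschitz, for $0<\mu\le1$,
\begin{equation}\label{GN}
\|\varrho w\|_{L^q}\les\|w\|_H^{1-\eps}\|w\|_V^\eps,\qquad\|w\|_{L^\infty(\Omega)}\les\mu^{-1}\|w\|_H+\mu\|\nabla w\|_{L^\infty}.
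\end{equation}
The norm of $H$ gives no information in the vacuum. We therefore need an inverse of the divergence whose values in $\Omega$ depend only on the data in $\Omega$.

\begin{lem}\label{lift}
There is a linear operator $\cR$, defined on the fields $R\in L^2_{loc}$ with $\|R\|_H<\infty$ and $g:=\dv R\in L^2$, such that $\dv\cR R=g$, $\cR R=0$ if $g=0$, and
\[
\|\cR R\|_H\les\|R\|_H,\qquad\|\cR R\|_V\les\|R\|_H+\|g\|_{L^2}.
\]
\end{lem}

\begin{proof}
Without vacuum take $\cR R=\nabla\Delta^{-1}g$. Otherwise let $O=\R^2\setminus\overline\Omega$, and let $\cE$ extend functions from $O$ to $\R^2$ by reflection and cutoff. Then $\cE\varphi|_\Omega$ has bounded support, and its $L^2$ and $H^1$ norms are controlled by those of $\varphi$ in a bounded Lipschitz domain $O'\subset O$. With $\bar\varphi$ the mean of $\varphi$ in $O'$, define
\[
\langle g_1,\varphi\rangle=-\int_\Omega R\cdot\nabla\big(\varphi-\cE(\varphi-\bar\varphi)\big)=\int_\Omega g\,(\varphi-\cE\varphi)-\bar\varphi\int_\Omega R\cdot\nabla\cE1.
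\]
The first expression and Poincar\'e's inequality give $\|\nabla\Delta^{-1}g_1\|_{L^2}\les\|R\|_H$. The second gives $\|g_1\|_{L^2}\les\|g\|_{L^2}+\|R\|_H$ and $g_1=g$ in $\Omega$. It also gives $g_1=0$ if $g=0$, since either $\cE1$ or $1-\cE1$ has compact support. If $O$ is bounded, the choice $\varphi=\cE1$ shows that $\int_O(g-g_1)=0$.

In a bounded or exterior Lipschitz domain the divergence has a right inverse $\mathcal B$ with zero boundary values and $\|\nabla\mathcal Bf\|_{L^2}\les\|f\|_{L^2}$, where $f$ must have mean zero in the bounded case \cite[Section III.3]{Ga}. We use it in $O$, extend by zero, and set $\cR R=\nabla\Delta^{-1}g_1+\mathcal B(g-g_1)$.
\end{proof}

If $N=\adj\nabla\xi$ is the adjugate of a bounded gradient, then $\partial_kN_{ki}=0$ and $\dv(Nw)=\tr(\nabla w\,N)$. Hence $\cR_Nw:=\cR(Nw)$ is bounded on $H$ and on $V$, with norm $\les\|N\|_{L^\infty}$. For a matrix $G$, put $\langle\cA_Gw,\phi\rangle=\int\nabla w\,G:\nabla\phi$, and let $\cA=\cA_I$.

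Let $\Phi$ be a bi-Lipschitz map that preserves orientation, area and $\varrho$. Define
\[
Y=X_{t,t_1}\circ\Phi,\quad\xi=Y-\mathrm{id},\quad v=\partial_t\xi=u\circ Y,\quad p=P\circ Y,\quad N=\adj\nabla\xi,\quad G=N+N^T+NN^T.
\]
In two dimensions $N$ is linear in $\xi$ and $(\nabla Y)^{-1}=I+N$. Thus \eqref{INS} becomes
\begin{equation}\label{L1}
-\Delta v+\nabla p=-\varrho\,\partial_tv+\dv(\nabla v\,G)-N^T\nabla p,\qquad\dv v=-\tr(\nabla v\,N).
\end{equation}
If $N$ is small in $L^\infty$, let $M=(I+\cR_N)^{-1}$. For $\phi\in V_0$ the field $(M\phi)\circ Y^{-1}$ is divergence-free. So, by \eqref{weak}, the functional $\pi=-M^*(\varrho\,\partial_tv+\cA v+\cA_Gv)\in V'$ vanishes on $V_0$. This gives a second form of the equations:
\begin{equation}\label{L2}
\varrho\,\partial_tv+\cA v+\pi=-\cA_Gv-\cR_N^*\pi,\qquad v+\cR_Nv\in V_0,\qquad\pi|_{V_0}=0.
\end{equation}
Both systems are polynomial in $(\xi,\pi,p)$, and $\Phi$ does not appear in them.

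\subsection{Linear and multilinear estimates}

From now on $\la$ runs over $\Lambda,\Lambda/2,\Lambda/4,\dots$, and $I_*=(1/8,1)$. For $f$ with values in a space $Z$, we denote by $\|f\|_{\la,0,Z}$ the norm of $\tau\mapsto f(\la^2\tau)$ in $L^2(I_*;Z)$. For $0<\alpha<1$, $\|f\|_{\la,\alpha,Z}$ is its norm in $B^\alpha_{2,\infty}(I_*;Z)$, obtained by adding $\sup_kk^{-\alpha}\|d_kf\|_{L^2}$. Here $d_k$ is the difference of step $k$ in $\tau$, and a prime will mean $\partial_\tau$. This space embeds in $C^{\alpha-1/2}$ if $\alpha>1/2$, and operator-valued $H^1(I_*)$ functions are multipliers on it. Set
\begin{align*}
n_\la(w)&=\la^2\|\partial_tw\|_{\la,1/4,H}+\la\|w\|_{\la,3/4,V},\\
\|w\|_{\E_0}&=\Lambda^{\eps/2}\sup_t\|w\|_H+\sum_\la\la^{-\eps}n_\la(w),\qquad\|w\|_\E=\|w\|_{\E_0}+\sum_\la\la^2\|\nabla w\|_{\la,0,C^\eps},\\
\|\xi\|_\Y&=\|\nabla\xi(t_1)\|_{C^\eps}+\|\partial_t\xi\|_\E,\qquad\|p\|_\PP=\sum_\la\la^2\big\|[p]_\eps\big\|_{\la,0,\R},\\
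\|f\|_\F&=\inf_{f=\varrho f_1+f_2}\sum_\la\la^{-\eps}\big(\la^2\|f_1\|_{\la,1/4,H}+\la\|f_2\|_{\la,3/4,V'}\big).
\end{align*}
For initial values we use $K(\la,w)=\inf_{\bar w\in V}(\|w-\bar w\|_H+\la\|\bar w\|_V)$ and
\begin{equation}\label{D}
\|w\|_\cD=\Lambda^{\eps/2}\|w\|_H+\sum_\la\la^{-\eps}K(\la,w)\les\|w\|_H^{1-\eps}\|w\|_V^\eps.
\end{equation}
If $w\in\E_0$, then $\partial_tw\in L^1(0,\Lambda^2;H)$. Choosing $\bar w=w(\la^2)$ gives $K(\la,w(0))\les\sum_{\mu\le\la}n_\mu(w)$. Since $\sum_{\la\ge\mu}\la^{-\eps}\les\mu^{-\eps}$, it follows that $\|w(0)\|_\cD\les\|w\|_{\E_0}$.

\begin{lem}\label{linear}
Let $v,w\in\E_0$ and $f\in\F$ satisfy $\varrho\,\partial_tv+\cA v+\pi=f$, $v+w\in V_0$ and $\pi|_{V_0}=0$. Then
\[
\|v\|_{\E_0}+\|\pi\|_\F\les\|v(0)\|_\cD+\|w\|_{\E_0}+\|f\|_\F.
\]
\end{lem}

\begin{proof}
Replacing $v$ by $v+w$ and $f$ by $f+\varrho\,\partial_tw+\cA w$, we may assume $w=0$. Write $f=\varrho f_1+f_2$, let $a_\la$ be the expression in parentheses in the definition of $\|f\|_\F$, and put $K_\la=K(\la,v(0))$. We have $\cR v(0)=0$ in $H$. Applying $I-\cR$ to a minimizer for $K_\la$, we find $\bar v\in V_0$ with $\|v(0)-\bar v\|_H+\la\|\bar v\|_V\les K_\la$. Testing with $v-\bar v$ gives
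\begin{equation}\label{en}
\sup_{t\le\la^2}\|v-\bar v\|_H\les K_\la+\|f_1\|_{L^1(0,\la^2;H)}+\|f_2\|_{L^2(0,\la^2;V')}\les K_\la+\sum_{\mu\le\la}a_\mu.
\end{equation}

Let $\zeta(\tau)$ be smooth, equal to $0$ for $\tau\le1/16$ and to $1$ on $I_*$. For $\tau<1$ the function $y=\zeta(v-\bar v)$ solves
\[
(y'+y,\phi)_H+\la^2\int\nabla y:\nabla\phi=(h_1,\phi)_H+\la\langle h_2,\phi\rangle,\qquad\phi\in V_0,
\]
with $h_1=\la^2\zeta f_1+(\zeta+\zeta')(v-\bar v)$ and $h_2=\la\zeta(f_2-\cA\bar v)$. Extend $h_1,h_2$ evenly across $\tau=1$, and solve on $\R$ by the Fourier transform in $\tau$ and the Lax-Milgram theorem. Testing with $\hat y(\omega)$ gives
\[
(1+|\omega|)^{1/2}\|\hat y\|_H+\la\|\hat y\|_V\les(1+|\omega|)^{-1/2}\|\hat h_1\|_H+\|\hat h_2\|_{V'}.
\]
We multiply by $(1+|\omega|)^{3/4}$ and use Plancherel's theorem on dyadic blocks:
\[
\|y\|_{B^{5/4}_{2,\infty}(H)}+\la\|y\|_{B^{3/4}_{2,\infty}(V)}\les\|h_1\|_{B^{1/4}_{2,\infty}(H)}+\|h_2\|_{B^{3/4}_{2,\infty}(V')}.
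\]
By the energy identity, this solution equals $\zeta(v-\bar v)$ for $\tau<1$. We interpolate the term $v-\bar v$ of $h_1$ between $L^2$ and $H^1$ and use \eqref{en}. For every $\eta>0$ this yields
\[
n_\la(v)\le\eta\big(n_\la(v)+n_{\la/2}(v)\big)+C_\eta\Big(K_\la+\sum_{\mu\le\la}a_\mu\Big).
\]
Sum with weight $\la^{-\eps}$ and absorb the first term. Finally, $\sup\|v\|_H$ is bounded by \eqref{en} with $\la=\Lambda$, and $\pi$ by the equation.
\end{proof}

The H\"older norms are recovered by elliptic regularity. First,
\begin{equation}\label{Lq}
\la^2\|\varrho\,\partial_tw\|_{\la,0,L^q}+\la^2\|\nabla w\|_{\la,0,L^2}\les\la^{-\eps}n_\la(w).
\end{equation}
Only the first term needs proof. Subtract from $w$ its mean over $I_*$ and extend it to $\tau\in\R$. Its dyadic block of time frequency $\omega\ge1$ is $O(\omega^{-5/4}n_\la)$ in $L^2(H)$ and $O(\la^{-1}\omega^{-3/4}n_\la)$ in $L^2(V)$. By \eqref{GN} it contributes $O(\la^{-\eps}\omega^{\eps/2-1/4}n_\la)$, which is summable in $\omega$.

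Second, we have the interior Schauder estimate for the Stokes system (see \cite{GM}): if $-\Delta w+\nabla p=f+\dv F$ and $\dv w=g$ in $B_2$, then
\begin{equation}\label{schauder}
\|\nabla w\|_{C^\eps(B_1)}+[p]_{C^\eps(B_1)}\les\|f\|_{L^q(B_2)}+\|F\|_{C^\eps(B_2)}+\|g\|_{C^\eps(B_2)}+\|\nabla w\|_{L^2(B_2)}.
\end{equation}
We apply it around every point $x_0$. A term $N^T\nabla\tilde p=\dv((\tilde p-\tilde p(x_0))N^T)$ in the equation contributes $C\|N\|_{C^\eps}[\tilde p]_\eps$.

\begin{lem}\label{product}
Let $\xi\in\Y$ and $N=\adj\nabla\xi$. Then $\tau\mapsto N(\la^2\tau)$ has norm $\les\|\xi\|_\Y$ in $H^1(I_*;C^\eps)$, uniformly in $\la$. Moreover,
\[
\|\cA_Nw\|_\F+\|\cR_Nw\|_{\E_0}\les\|\xi\|_\Y\|w\|_\E,\qquad\|\cR_N^*\pi\|_\F\les\|\xi\|_\Y\|\pi\|_\F.
\]
The bound for $\cA_N$ extends to transposes and products of such matrices.
\end{lem}

\begin{proof}
The first claim follows by integrating $\partial_tN=\adj\nabla\partial_t\xi$ from $t_1$. By the multiplier property it gives all the bounds, except for the term $\cR_{N'}w$ in $(\cR_Nw)'$. For this term we use, on $I_*$,
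\begin{equation}\label{star}
\|d_k(\cR_{N'}w)\|_{L^2(H)}\les\|d_kN'\|_{L^\infty(L^2)}\|w\|_{L^2(L^\infty(\Omega))}+\|N'\|_{L^2(L^\infty)}\|d_kw\|_{L^\infty(H)},
\end{equation}
and $\|\cR_{N'}w\|_{L^2(H)}\les\|N'\|_{L^\infty(L^2)}\|w\|_{L^2(L^\infty(\Omega))}$. Here $\|N'\|_{C^{1/4}(L^2)}\les\la\,n_\la(\partial_t\xi)$ and $\|d_kw\|_H\le k^{1/2}n_\la(w)$. The inequality $\|\nabla w\|_{L^\infty}\les\la^{-1}\|\nabla w\|_{L^2}+\la^\eps\|\nabla w\|_{C^\eps}$ gives $\la^2\|\nabla w\|_{\la,0,L^\infty}\les\la^\eps\|w\|_\E$. Then \eqref{GN} with $\mu=\la^{1-\eps/2}$ gives $\la\|w\|_{\la,0,L^\infty(\Omega)}\les\|w\|_\E$. Therefore
\[
\|\cR_{N'}w\|_{B^{1/4}_{2,\infty}(I_*;H)}\les n_\la(\partial_t\xi)\|w\|_\E+\|\xi\|_\Y\,n_\la(w),
\]
and we sum with weight $\la^{-\eps}$.
\end{proof}

\subsection{Time regularity of the solution}

We now check that the solution belongs to these spaces and is small in them.

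\begin{lem}\label{base}
For $\Phi=\mathrm{id}$ we have $\|\xi\|_\Y+\|p\|_\PP\to0$ as $\Lambda\to0$, uniformly in case {\rm(b)}.
\end{lem}

\begin{proof}
We start from
\begin{equation}\label{small}
\sup_{t\le\la^2}\|v(t)-v(0)\|_H+\|\nabla u\|_{L^2(0,\la^2;L^2)}\les\la^\sigma.
\end{equation}
In case (a) this is \eqref{relative}, with $\bar u$ the truncation of $u_0\in H^\sigma$ to frequencies below $1/\la$. In case (b) it holds because $\sqrt\rho D_tu$ and $\nabla u$ are bounded in $L^2$. From $\|\nabla u\|_{L^\infty}\les\|\nabla u\|_{L^2}^{1/3}\|\nabla^2u\|_{L^4}^{2/3}$ and Proposition \ref{flow}(iii) we get $\int_{\la^2/4}^{\la^2}\|\nabla u\|_{L^\infty}dt\les\la^{\sigma/3}$. So $N$ is small in $L^\infty$ for small $\Lambda$, and $M$ is defined.

By \eqref{class}, and \eqref{GN} with $\mu=\la$, the following hold on $I_*$ with bounds independent of $\la$:
\[
v'\in L^\infty(H),\qquad\la v\in H^1(V)\cap L^2(L^\infty(\Omega)),\qquad N'\in L^2(L^\infty),\qquad\la^{-1}N'\in H^1(L^2).
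\]
Thus $d_kN$ and $d_kM$ are $O(k^{1/2})$ uniformly in $\tau$, and \eqref{star} with $w=v$ is $O(k^{1/2})$. Let $y=v+\cR_Nv$, so that $y'=(I+\cR_N)v'+\cR_{N'}v$. Then $\la y'$ is bounded in $L^2(V_0)$ and
\[
Md_ky'=d_kv'+O(k^{1/2})\quad\text{in }L^2(H).
\]
The condition $\pi|_{V_0}=0$ reads $(v',M\phi)_H=\la\langle F,\phi\rangle$ for $\phi\in V_0$, where $F=-\la M^*\cA_{I+G}v$ is bounded in $H^1(V')$. Taking differences,
\[
(d_kv',M\phi)_H=\la\langle d_kF,\phi\rangle-\big(v'(\cdot+k),(d_kM)\phi\big)_H.
\]
We choose $\phi=d_ky'$ and integrate in $\tau$ to find $\|d_kv'\|_{L^2(H)}^2\les k+k^{1/2}\|d_kv'\|_{L^2(H)}$. Hence $v'$ is bounded in $B^{1/2}_{2,\infty}(I_*;H)$. Interpolating this bound, and that of $\la v$ in $H^1(V)$, with \eqref{small}, we obtain $n_\la(v)\les\la^{\sigma/6}$. In particular $\|v\|_{\E_0}\to0$.

Finally, \eqref{stokes}, Morrey's inequality and \eqref{Lq} give
\[
\sum_\la\la^2\|\nabla u\|_{\la,0,C^\eps}+\|P\|_\PP\les\Lambda^{\sigma/6-\eps}.
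\]
By Gr\"onwall's inequality $\nabla X_{t,t_1}$ is bounded in $C^\eps$, so the same bound holds for $\nabla v$ and $p$.
\end{proof}

\subsection{Tangential regularity}

Assume $\partial D(t_1)\in C^{1+s}$ and fix one of its points. After a rigid motion this point is the origin, and near it $D(t_1)=\{x_2<f(x_1)\}$ with $f\in C^{1+s}$ compactly supported. Let $\Psi(x)=(x_1,x_2+f(x_1))$. Let $S_\theta$ be the flow of $-\nabla^\perp(x_2\chi_0)$, where $\chi_0$ is a cutoff that equals $1$ near $0$ and is supported where $\Psi$ flattens the boundary. This flow is smooth, preserves area and both half-planes, and is the translation by $\theta e_1$ near $0$ for small $\theta$. Therefore
\[
\Phi_\theta=\Psi\circ S_\theta\circ\Psi^{-1}
\]
is a group of maps that preserve area and $\varrho$, and $|\partial_\theta\Phi_\theta|\le C$.

If $g_j$ is a Littlewood-Paley block of frequency $2^j$, $j\ge0$, then
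\[
\|\delta_h^m(g_j\circ S_\theta)\|_{W^{i,b}}\les2^{ij}\min(1,2^jh)^m\|g_j\|_{L^b},\qquad i=0,1,\quad b=2,\infty.
\]
We interpolate in $i$ and use $\sum_j2^{-jr}\min(1,2^jh)^m\les h^{\min(m,r)}$. Applied to $g=\nabla\Psi\in C^s$, and in case (a) to $g=u_0\circ\Psi\in B^s_{2,\infty}$, this shows that
\begin{equation}\label{data}
\theta\mapsto\nabla\Phi_\theta\ \text{ is }\cC^r\text{ in }C^\eps,\qquad\text{and in case (a)}\quad\theta\mapsto u_0\circ\Phi_\theta\ \text{ is }\cC^r\text{ in }\cD.
\end{equation}

Let $U_\theta=(\xi_\theta,\pi_\theta,p_\theta)$ be the unknowns associated with $\Phi_\theta$, measured in $\Y\times\F\times\PP$. Then $v_\theta=v\circ\Phi_\theta$ and $p_\theta=p\circ\Phi_\theta$. Given $\eta>0$, we can choose first $\Lambda$ and then $\theta_0$ so that
\begin{equation}\label{eta}
\|U_\theta\|\le\eta\qquad\text{for }|\theta|\le\theta_0.
\end{equation}
For $\xi_\theta$ and $p_\theta$ this follows from Lemma \ref{base} and \eqref{data}. For $\pi_\theta$ it follows from Lemma \ref{product} and the Neumann series of $M^*$ in $\F$.

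\begin{prop}\label{param}
There is $\eta>0$ such that \eqref{eta} implies the following. If $0<r'\le r$ and $\theta\mapsto v_\theta(0)$ is $\cC^{r'}$ in $\cD$, then $\theta\mapsto U_\theta$ is $\cC^{r'}$ on $[-\theta_0,\theta_0]$.
\end{prop}

\begin{proof}
Let $\omega_m=\sup_\theta\|\delta_h^mU_\theta\|$, which is finite by \eqref{eta}. We apply $\delta_h^m$ to \eqref{L2} and use Lemma \ref{linear}. Then we apply $\delta_h^m$ to \eqref{L1} and use \eqref{schauder} and \eqref{Lq}. All the nonlinear terms are bounded bilinear or trilinear functions of $U_\theta$, by Lemma \ref{product}, and we expand them by \eqref{leib}. The terms in which all $m$ differences fall on one factor have coefficient $1$. Hence
\[
\omega_m\le C_mh^{\min(m,r')}+C\eta\,\omega_m+C_m\sum\prod_i\omega_{j_i},
\]
with $C$ independent of $m$. The sum is over pairs and triples with $\sum j_i=m$ and $1\le j_i<m$. Fix $\eta$ with $C\eta\le1/2$. Since $\sum\min(j_i,r')\ge\min(m,r')$, induction on $m$ gives $\omega_m\les h^{\min(m,r')}$.
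\end{proof}

Suppose that $U_\theta$ is $\cC^r$, and parametrize $\partial D(t)$ locally by $z(\alpha)=X_{t,t_1}(\Psi(\alpha,0))$. For small $\alpha$ and $\theta$ we have $Y_\theta(\Psi(\alpha,0))=z(\alpha+\theta)$. Thus, for $m>s$ and uniformly in $t$, near $\alpha=0$,
\begin{equation}\label{curve}
|\delta_h^{m+1}\partial_\alpha z|\le h^\eps\|\delta_h^m\partial_\alpha z\|_{C^\eps}\les h^{\eps+r}=h^s.
\end{equation}
Finitely many such charts cover the boundary, so $X_{t,t_1}$ restricted to $\partial D(t_1)$ is bounded in $C^{1+s}$. Since $X_{t,t_1}$ is a $C^{1+\eps}$ diffeomorphism, $\partial D(t)\in C^{1+s}$. In case (a), \eqref{data} and Proposition \ref{param} therefore prove Theorem \ref{main} on $[0,\Lambda^2]$.

\subsection{Positive times}\label{sec:pos}

We return to the original time variable. Let $t_1>0$ with $\partial D(t_1)\in C^{1+s}$. There is $\Lambda$, uniform for $t_1$ in compact subsets of $(0,\infty)$, such that Proposition \ref{param} applies on $[t_0,t_0+\Lambda^2]$ for all $t_0\in[t_1-\Lambda^2,t_1]$. We obtain its hypothesis by a bootstrap.

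Suppose that $\theta\mapsto v_\theta(t_0)$ is $\cC^{r'}$ in $V$, as is the case for $r'=0$. We have $\|w\circ\Phi_h-w\|_H\les h\|\nabla w\|_{L^2}$. Taking $w=\delta_h^{m-1}v_\theta(t_0)$ with $m\ge r'+1$ and using the group property, we get
\begin{equation}\label{gain}
\|\delta_h^mv_\theta(t_0)\|_H^{1-\eps}\,\|\delta_h^mv_\theta(t_0)\|_V^\eps\les h^{r'+1-\eps}.
\end{equation}
By \eqref{D}, $v_\theta(t_0)$ is $\cC^{r''}$ in $\cD$ for every non-integer $r''\le\min(r,r'+1/2)$. Then $U_\theta$ is $\cC^{r''}$, and so $v_\theta(t)$ is $\cC^{r''}$ in $V$ for every $t\in(t_0,t_0+\Lambda^2]$.

We repeat this with increasing initial times in $[t_1-2\Lambda^2/3,t_1-\Lambda^2/3]$, and reach the exponent $r$ in finitely many steps. Thus \eqref{curve} holds for $|t-t_1|\le\Lambda^2/3$. As $\Lambda$ is locally uniform, finitely many such intervals connect $t_1$ to any positive time. This proves Theorem \ref{positive}. Starting from a small positive time and composing the maps $X_{t,t_1}$ along the boundary completes the proof of Theorem \ref{main}. \qed

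\section{Optimality of the exponent}

Here we show that the boundary can be exactly as rough as Theorem \ref{main} allows.

\begin{thm}\label{sharp}
For every $s>0$ there are a $C^\infty$ domain $D_0$ and a compactly supported divergence-free $u_0\in B^s_{2,\infty}$ such that, for all densities \eqref{patch},
\[
\partial D(t)\notin C^{1+s'}\qquad\text{for all }s'>s\text{ and all }t>0.
\]
Consequently, for $0\le\sigma<s'$, velocities in $H^\sigma$ do not in general preserve $C^{1+s'}$ regularity.
\end{thm}

\begin{proof}
Let $D_0$ coincide with $\{x_2<0\}$ in $B_5$, and set
\[
\psi=\chi(x)|x|^{2+s}\cos(2\pi\log_2|x|),\qquad u_0=-\Delta\nabla^\perp\psi.
\]
Up to a smooth function, $\psi=\sum_j2^{-j(2+s)}\psi_*(2^jx)$ with $\psi_*\in C_c^\infty$. Hence $u_0\in B^s_{2,\infty}$. By Theorem \ref{positive} it suffices to prove the claim at one small time $T$.

We use case (a) of Section 4, with $\Psi=\mathrm{id}$ and $\chi_0=1$ on $B_4$. In $B_3$ the operator $\delta_h$ is then the difference in $x_1$. Fix $m>s+1$. For $T\le\Lambda^2$ put
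\[
\eta_T=\int_0^T\big(\|\nabla v\|_{C^\eps}+[p]_\eps\big)dt,
\]
which tends to $0$ with $T$. Below, $C$ does not depend on $T$, and $o(\cdot)$ refers to $h\to0$ with $T$ fixed.

Let $w$ be the convolution of $\rho_0u_0$ with the fundamental solution of the Stokes system. On the support of $u_0$ we have $\rho_0=\bar\rho+\frac12(\rho_2-\rho_1)\operatorname{sgn}x_2$. The field $(\operatorname{sgn}x_2)u_0$ is invariant under reflection in the horizontal axis, so it does not contribute to $w_2$ on that axis. Therefore
\[
\partial_1w_2(\alpha,0)=\bar\rho\,g(\alpha),\qquad g(\alpha):=\partial_1^2\psi(\alpha,0).
\]

Integrating \eqref{L1} over $(0,T)$, we see that $y=\xi(T)-w$ solves
\begin{gather*}
-\Delta y+\nabla\tilde p=-\rho_0v(T)+\int_0^T\big(\dv(\nabla v\,G)-N^T\nabla p\big)dt,\qquad\dv y=-\int_0^T\tr(\nabla v\,N)\,dt.
\end{gather*}
We apply $\delta_h^m$ and \eqref{schauder}, recalling that $U_\theta$ is $\cC^r$. In the time integrals, the terms with all the differences on one factor contribute $C\eta_Th^r$, and the others $o(h^r)$. By \eqref{GN} and \eqref{gain}, $\|\rho_0\delta_h^mv(T)\|_{L^q(B_2)}=o(h^r)$. Also $\|\nabla\delta_h^my\|_{L^2(B_2)}\les h^s$, since $|\nabla\delta_h^m\xi|\le h^\eps\|\nabla\delta_h^{m-1}\xi\|_{C^\eps}$ and $\|\delta_h^mu_0\|_{L^2}\les h^s$. So $\|\nabla\delta_h^my\|_{C^\eps(B_1)}\le C\eta_Th^r+o(h^r)$. Let $z(\alpha)=X_T(\alpha,0)$. One more difference gives, near $\alpha=0$,
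\begin{equation}\label{principal}
|\delta_h^{m+1}(\partial_\alpha z_2-\bar\rho\,g)|\le C\eta_Th^s+o(h^s).
\end{equation}

Suppose that $\partial D(T)\in C^{1+s'}$, where we may take $s<s'<s+1$. As $|\partial_\alpha z-e_1|\le C\eta_T$, locally $z_2=f(z_1)$ with $f\in C^{1+s'}$. Thus $\partial_\alpha z_2=f'(z_1)\partial_\alpha z_1$, where $f'(z_1)\in C^{s'}$, $|f'(z_1)|\le C\eta_T$ and $\|\partial_\alpha z_1\|_{C^s}\le C$. By \eqref{leib}, $|\delta_h^{m+1}\partial_\alpha z_2|\le C\eta_Th^s+o(h^s)$, and \eqref{principal} gives
\begin{equation}\label{contra}
\bar\rho\,|\delta_h^{m+1}g|\le C\eta_Th^s+o(h^s)\qquad\text{near }0.
\end{equation}
But $g(\alpha/2)=2^{-s}g(\alpha)$ for small $\alpha>0$, and $g$ is not a polynomial there. Fix small $\alpha_0,h_0>0$ with $\delta_{h_0}^{m+1}g(\alpha_0)\ne0$. Along $(\alpha,h)=2^{-j}(\alpha_0,h_0)$, the quantity $h^{-s}|\delta_h^{m+1}g(\alpha)|$ is a positive constant. This contradicts \eqref{contra} if $T$ is small. For the last assertion take $\sigma<s<s'$, so that $B^s_{2,\infty}\subset H^\sigma$.
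\end{proof}

\section{Persistence of finite length}

We turn to velocities that only have finite energy.

\begin{thm}\label{length}
Let $D_0$ be Lipschitz and $u_0\in L^2$. Then $\partial D(t)$ is a rectifiable Jordan curve for all $t\ge0$, and its length is bounded on bounded time intervals.
\end{thm}

\begin{proof}
The flow between positive times is Lipschitz, so it suffices to consider $t\le t_*$, with $t_*<1$ so small that the displacement in \eqref{displ} is less than $\sqrt t$. For $a\in\partial D_0$ set
\[
Q(t,a)=\sup_{B(a,\sqrt t)}|\nabla u(t)|,\qquad F(a)=\int_0^{t_*}Q(t,a)\,dt.
\]
Then $|\nabla X_{t,t_0}(a)|\le e^{F(a)}$ for $0<t_0\le t\le t_*$. Length is lower semicontinuous under uniform convergence. Letting $t_0\to0$, the length of $\partial D(t)$ is thus at most $\int_{\partial D_0}e^Fd\mathcal H^1$.

Sobolev's inequality gives
\[
Q(t,a)^4\les\int_{B(a,\sqrt t)}\big(t^{-1}|\nabla u|^4+t|\nabla^2u|^4\big)dx.
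\]
A ball of radius $\sqrt t$ meets $\partial D_0$ in length $O(\sqrt t)$, so
\[
\|Q(t)\|_{L^4(\partial D_0)}\les t^{-3/8}\big(t^{1/4}\|\nabla u\|_{L^4}+t^{3/4}\|\nabla^2u\|_{L^4}\big).
\]
The last factor is in $L^2(0,t_*)$, by \eqref{class} and Proposition \ref{flow}(iii). For $\la^2<t_*$, the Cauchy-Schwarz inequality now yields
\[
\Big\|\int_0^{\la^2}Q\,dt\Big\|_{L^4(\partial D_0)}\les\la^{1/4},\qquad\int_{\la^2}^{t_*}Q\,dt\le\int_{\la^2}^{t_*}\|\nabla u\|_{L^\infty}dt\le C\sqrt{\log(1/\la)}.
\]
By Chebyshev's inequality, $\mathcal H^1\{F>1+C\sqrt{\log(1/\la)}\}\les\la$. So $F$ has a Gaussian tail, and $e^F$ is integrable.
\end{proof}

\section{Loss of Lipschitz regularity}

In this last section we show that finite energy does not keep the boundary a graph.

\begin{thm}\label{spiral}
Let $\rho_0$ be as in \eqref{patch}, with $\partial D_0\in C^{1+\gamma}$ for some $\gamma\in(0,1)$ and $0\in\partial D_0$. Let
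\[
u_0(x)=\chi(x)\,\frac{x^\perp}{|x|^2\log(1/|x|)}\in L^2.
\]
For every $t>0$, as $a\to0$ along either arc of $\partial D_0\setminus\{0\}$, a continuous determination of the argument satisfies
\[
\arg\big(X_t(a)-X_t(0)\big)=\frac{\rho_1+\rho_2}4\log\log\frac1{|a|}+O(1).
\]
Hence $\partial D(t)$ turns infinitely many times around $X_t(0)$ and is not a graph near this point in any direction. In particular, $D(t)$ is not a Lipschitz domain.
\end{thm}

\begin{proof}
Let $x(t)=X_t(0)$, $L=\log(1/t)$ and $\vartheta(t)=-\frac{\bar\rho}2\log L$. Primes now denote derivatives in $t$. We will show that, for small $t_*$,
\begin{equation}\label{normal}
\nabla u(t,x(t))=\vartheta'J-E'+R,\qquad t^{-1/2}E\in L^2(0,t_*),\quad R\in L^1(0,t_*).
\end{equation}
The rotation $\vartheta'J$, which is not integrable at $t=0$, will then govern the motion of short chords.

\medskip\noindent\emph{Step 1: size of the velocity.} We take $\bar u=(1-\chi(x/\la))u_0$ in \eqref{relative} and find $\int_0^t\|\nabla u\|_{L^2}^2\les1/L$. Summing over the ranges $L\sim2^k$ shows that $L^{1/3}\nabla u\in L^2(0,t_*;L^2)$. Let $\ell_*=\sqrt t\,L$. By \eqref{g} and H\"older's inequality,
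\[
W(t):=\ell_*^{-1}+\ell_*^{1/4}\|\nabla u\|_{L^{8/3}}\in L^2(0,t_*).
\]
By \eqref{local} and \eqref{displ}, $|u(t)|\les W(t)$ in $B(x(t),\ell_*)$.

\medskip\noindent\emph{Step 2: momentum at scale $\ell$.} Choose a radial $\psi\in C_c^\infty(B_1)$ with $\Delta\psi(0)=-1/(2\pi)$, that is, $\int_0^\infty k^3\hat\psi(k)\,dk=1$. Calder\'on's reproducing formula then writes the Dirac mass as $\varphi+\int_0^1\ell^{-2}(\Delta^2\psi)(\cdot/\ell)\frac{d\ell}\ell$, with $\varphi\in C_c^\infty$. Consider the divergence-free fields
\[
\phi^{ij}=(e_i\Delta-\nabla\partial_i)\partial_j\psi,\qquad\phi_\ell^{ij}(t,y)=\ell^{-1}\phi^{ij}\big((y-x(t))/\ell\big),
\]
and the matrices
\[
m(t,\ell)=\int\rho u\cdot\phi_\ell,\qquad b(t,\ell)=\int u\cdot\Delta\phi_\ell,\qquad c(t,\ell)=\int\rho u\cdot\big((u-x')\cdot\nabla\phi_\ell\big).
\]
The momentum equation and the reproducing formula give
\begin{equation}\label{mb}
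\partial_tm=b+c,\qquad\nabla u(t,x(t))=(\varphi*\nabla u)(t,x(t))-\int_0^1b\,\frac{d\ell}\ell.
\end{equation}
Here $|b|\les\min(\ell^{-1}\|\nabla u\|_{L^2},\ell^{1/2}\|\nabla^2u\|_{L^4})$. The mean of $\rho|u|$ in $B(x(t),\ell)$ is $O(\ell^{-1})$, and it is $O(W)$ if $\ell\le\ell_*$. In the same ball $|u-x'|\les\ell^{1/4}\|\nabla u\|_{L^{8/3}}$. Consequently
\begin{equation}\label{c}
|m|\les\ell W\quad\text{for }\ell\le\ell_*,\qquad\int_0^1|c|\,\frac{d\ell}\ell\les W^2\in L^1(0,t_*).
\end{equation}

At $t=0$ the function $u_0\cdot\phi_\ell^{ij}$ is even. Moreover, $\rho_0(y)+\rho_0(-y)=2\bar\rho$ except for a set of angles of measure $O(|y|^\gamma)$. So we may replace $\rho_0$ by $\bar\rho$ with an error $O(\ell^\gamma)$. In polar coordinates, for small $\ell$,
\begin{equation}\label{m0}
m(0,\ell)=\pi\bar\rho\,J\int_0^1\frac{\partial_k(\Delta\psi)(k)}{\log(1/(\ell k))}\,dk+O(\ell^\gamma)=\frac{\bar\rho\,J}{2\log(1/\ell)}+O\Big(\frac1{\log^2(1/\ell)}\Big),
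\end{equation}
where $k$ is the radial variable.

\medskip\noindent\emph{Step 3: proof of \eqref{normal}.} Define
\[
E(t)=\int_0^{\sqrt t}m(t,\ell)\frac{d\ell}\ell+\int_{\sqrt t}^1\int_0^tb(\tau,\ell)\,d\tau\frac{d\ell}\ell.
\]
Then $t^{-1/2}|E|\les W+t^{-1}\int_0^t\|\nabla u\|_{L^2}$, which is in $L^2(0,t_*)$ by Hardy's inequality. By the first identity in \eqref{mb},
\[
E'=\int_0^1b\,\frac{d\ell}\ell+\frac{m(0,\sqrt t)}{2t}+\int_0^{\sqrt t}c\,\frac{d\ell}\ell+\frac1{2t}\int_0^tc(\tau,\sqrt t)\,d\tau.
\]
The last two terms are in $L^1(0,t_*)$, by \eqref{c} and Fubini's theorem. By \eqref{m0}, the second term is $\vartheta'J+O(t^{-1}L^{-2})$. The second identity in \eqref{mb} now gives \eqref{normal}.

Since $t^{1/2}\vartheta'$ and $t^{1/2}\|\nabla u\|_{L^\infty}$ are in $L^2(0,t_*)$, \eqref{normal} shows that both the oscillation and the mean of $E$ over $(t,2t)$ tend to $0$ with $t$. Hence $E(t)\to0$.

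\medskip\noindent\emph{Step 4: rotation of the chords.} Let $a\in\partial D_0$ with $0<|a|^2<t_*$, and put
\[
\zeta=X_t(a)-x(t),\qquad\tilde\zeta=e^{-\vartheta J}(I+E)\zeta.
\]
We have $\zeta'=\nabla u(t,x(t))\zeta+O(|\zeta|^{3/2}\|\nabla^2u\|_{L^4})$. For $t_*$ so small that $|E|\le1/2$, \eqref{normal} yields
\[
|\tilde\zeta'|\les\Big(|R|+|E|\big(|\vartheta'|+\|\nabla u\|_{L^\infty}\big)+|\tilde\zeta|^{1/2}\|\nabla^2u\|_{L^4}\Big)|\tilde\zeta|.
\]
The first two terms in parentheses are integrable on $(0,t_*)$. For the third,
\[
|a|^{1/2}\int_{|a|^2}^{t_*}\|\nabla^2u\|_{L^4}dt\les\|t^{3/4}\nabla^2u\|_{L^2(0,t_*;L^4)}.
\]
Furthermore, $\zeta(|a|^2)=a+o(|a|)$ by \eqref{displ}. If $t_*$ is small enough, independently of $a$, a continuity argument keeps $|\tilde\zeta|\le2|a|$ on $[|a|^2,t_*]$ and gives
\[
\big|\zeta(t_*)-e^{(\vartheta(t_*)-\vartheta(|a|^2))J}a\big|\le|a|/2.
\]
Along each arc $\arg a$ converges, and $-\vartheta(|a|^2)=\frac{\bar\rho}2\log\log(1/|a|)+O(1)$. This proves the formula at $t=t_*$. For any other $t>0$, $X_{t,t_*}$ is an orientation-preserving $C^1$ diffeomorphism, so it changes the continuous argument of short chords by a bounded amount.

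Finally, every line through $x(t)$ meets $\partial D(t)$ at other points arbitrarily close to $x(t)$. This is impossible for a graph.
\end{proof}

\begin{rem}
The datum of Theorem \ref{spiral} is a sum over $j\ge1$ of smooth bumps at scale $2^{-j}$ with $L^2$ norm $O(1/j)$. The block of frequency $2^k$ of the $j$-th bump is $O(2^{-|j-k|}/j)$ in $L^2$. Hence $u_0\in\dot B^0_{2,b}$ for every $b>1$, whereas for $b=1$ Lipschitz drops remain Lipschitz \cite{SV}.
\end{rem}

\end{document}
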